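# Macdonald's operators for Kac–Moody root systems and the affine Macdonald conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit formula for a commuting family of Macdonald difference operators attached to an arbitrary symmetrizable Kac–Moody root system, and prove duality and evaluation identities for their eigenfunctions. For $\widehat{sl}_n$ this yields a closed formula for the operators that Etingof obtained from central elements. As an application we prove the affine denominator and evaluation conjectures of Etingof–Kirillov and Rains–Sun–Varchenko for all $n$ and $k$, as identities of formal series.

## 1. Ordered products and the case of rank one.

**1.1.** Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with simple roots $\alpha_i$ and Weyl group $W$. Let $Q^+$ be the monoid spanned by the $\alpha_i$, and let $R^+$ be the set of positive *real* roots. We work in a rational form $\mathfrak h^*$ of the weight space, with an invariant form for which the $(\alpha_i,\alpha_i)$ are positive even integers. Let $P$ and $P^+$ be the sets of integral and dominant integral weights.

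Let $q$ and $t_\alpha$ ($\alpha$ a real root) be variables, with $t_{w\alpha}=t_\alpha$. Parameters of different orbits may be identified. Put $q_\alpha=q^{(\alpha,\alpha)/2}$. Let $F$ be the field generated over $\mathbb Q$ by all rational powers of these variables. A bar denotes the automorphism inverting all of them. Fix a homomorphism $t^\rho$ from $\mathfrak h^*$ to the monomials in the $t_\alpha$, with $t^\rho(\alpha_i)=t_{\alpha_i}$.

We write $\operatorname{Exp}f=\exp\sum_{m\ge1}f^{[m]}/m$, where $f^{[m]}$ is obtained by raising every variable to the power $m$. Thus $(z;q)_\infty=\operatorname{Exp}(-z/(1-q))$.

**1.2.** Define operators on formal exponentials by
$$X^\mu e^\lambda=e^{\lambda+\mu},\qquad T_\nu e^\lambda=q^{(\nu,\lambda)}e^\lambda,\qquad Y^\nu=t^\rho(\nu)T_\nu .$$
Let $\mathcal D$ be the algebra of formal sums $\sum c_{\mu\nu}X^\mu Y^\nu$ over $F$ supported in finitely many sets $(\mu_0-Q^+)\times(\nu_0-Q^+)$. The *symbol* of such a sum is $\sum c_{\mu\nu}x^\mu y^\nu$. The anti-involution $*$ exchanging $X^\mu$ and $Y^\mu$ swaps $x$ and $y$ in the symbol.

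For $u=(a,b)\in\mathbb Z^2$ put $Z_u^\mu=q^{ab(\mu,\mu)/2}X^{a\mu}Y^{b\mu}$. Then
$$Z_u^\mu Z_u^\nu=Z_u^{\mu+\nu},\qquad Z_u^\mu Z_{u'}^\mu=q^{-\det(u,u')(\mu,\mu)/2}Z_{u+u'}^\mu. \tag{1}$$
We write $f_u$ for the image of a series $f$ under $e^\mu\mapsto Z_u^\mu$. We abbreviate $(1,0)$ to $10$, and so on, and put $f(X)=f_{10}$, $f(Y)=f_{01}$.

A *ray* is a pair $(a,b)$ of coprime nonnegative integers. Rays are ordered by the slope $b/a$. Rays $u<u'$ are *neighbors* if $\det(u,u')=1$. In that case $X^\mu\mapsto Z_u^\mu$, $Y^\mu\mapsto Z_{u'}^\mu$ defines an endomorphism $\pi_{u,u'}$ of $\mathcal D$, which sends $Z^\mu_{(a,b)}$ to $Z^\mu_{au+bu'}$. Put $\tau=\pi_{11,01}$ and $\tau'=\pi_{10,11}$.

**1.3.** For a series $\psi=1+\sum_{\beta>0}\psi_\beta e^{-\beta}$, define
$$S[\psi]=\prod_{10<u<01}\psi_u, \tag{2}$$
where the product is over rays and the slope increases from left to right. All terms of $\psi_u-1$ have total height at least $a+b$, so the product converges. It is fixed by $*$. Splitting it at slope $1$ shows that it solves
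$$G=\tau'(G)\,\psi_{11}\,\tau(G). \tag{3}$$

Call $G$ *interior* if $G-1$ involves only monomials $X^{-\beta}Y^{-\gamma}$ with $\beta,\gamma>0$. Both $\tau$ and $\tau'$ raise the total height of such monomials. Hence $S[\psi]$ is the only interior solution of (3).

**1.4.** For $\alpha\in R^+$ set
$$H_\alpha=\frac{(q_\alpha e^{-\alpha};q_\alpha)_\infty}{(q_\alpha t_\alpha^{-1}e^{-\alpha};q_\alpha)_\infty},\qquad 
\phi_\alpha=\frac{H_\alpha}{\bar H_\alpha}=\frac{(e^{-\alpha};q_\alpha)_\infty\,(q_\alpha e^{-\alpha};q_\alpha)_\infty}{(t_\alpha e^{-\alpha};q_\alpha)_\infty\,(q_\alpha t_\alpha^{-1}e^{-\alpha};q_\alpha)_\infty}. \tag{4}$$

Fix a simple root $\alpha=\alpha_i$. For the rest of this section we write $q,t$ for $q_\alpha,t_\alpha$. Let $P^{(i)}=\{\mu:(\mu,\alpha^\vee)\in\mathbb Z\}$. Let $\mathcal A_i$ be the algebra of finite sums $\sum c(X^\alpha)X^\mu T_\nu$, with $c$ rational and $\mu,\nu\in P^{(i)}$, that commute with $s_i$ and preserve $F[P^{(i)}]^{s_i}$. We embed $\mathcal A_i$ in $\mathcal D$ by expanding in $X^{-\alpha}$. For a ray $u\neq10$ put
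$$\Pi_u=H_\alpha(X)\prod_{10<u'<u}(\phi_\alpha)_{u'} .$$

**Theorem 1.** *(i) One has*
$$\Pi_{01}=\sum_{j\ge0}(qt^{-1}X^{-\alpha})^j\,\frac{(t;q)_j\,(tY^{-\alpha};q)_j}{(q;q)_j\,(qY^{-\alpha};q)_j}. \tag{5}$$

*(ii) For every ray $u\ne10$ and every $f\in F[P^{(i)}]^{s_i}$, the operator $\Pi_uf_u\Pi_u^{-1}$ lies in $\mathcal A_i$.*

**Remark.** Theorem 1 is essentially the consistency of Bousseau's quantum scattering diagram for the once-punctured torus [B]. Related products occur for the $\mathcal N=2^*$ gauge theory [Lo]. The bracket used below is the skein relation of the torus. We give a direct proof.

**1.5. Proof of Theorem 1.** Write $\phi=\phi_\alpha$, $\omega=\alpha/2$, $z_u=Z_u^\omega$ and $\theta_u=z_u+z_u^{-1}$.

(i) Denote the right side of (5) by $H_\alpha(X)R$. Jackson's transformation [GR, (III.4)] gives
$$R=\sum_{j\ge0}\frac{(-1)^jq^{j(j+1)/2}(t;q)_j(q/t;q)_j}{(q;q)_j}\cdot\frac{X^{-j\alpha}}{(qX^{-\alpha};q)_j}\cdot\frac{Y^{-j\alpha}}{(qY^{-\alpha};q)_j}.$$
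So $R$ is interior and $R^*=R$. Comparing coefficients of $X^{-j\alpha}$ shows that $H_\alpha(X)R$ conjugates $\theta_{01}$ into Macdonald's operator
$$M=\frac{1-t^{-1}X^{-\alpha}}{1-X^{-\alpha}}Y^{\omega}+\frac{1-tX^{-\alpha}}{1-X^{-\alpha}}Y^{-\omega}\in\mathcal A_i .$$
Moreover $H_\alpha(X)^{-1}MH_\alpha(X)=z_{01}+\phi_{10}^{-1}z_{01}^{-1}\phi_{10}$. For neighbors $u<u'$ put $R_{u,u'}=\pi_{u,u'}(R)$. Applying $*$ and $\pi_{u,u'}$, we obtain
$$R_{u,u'}\theta_{u'}R_{u,u'}^{-1}=z_{u'}+\phi_u^{-1}z_{u'}^{-1}\phi_u,\qquad R_{u,u'}^{-1}\theta_uR_{u,u'}=z_u+\phi_{u'}z_u^{-1}\phi_{u'}^{-1}. \tag{6}$$

Put $\{A,A'\}=(q^{1/4}AA'-q^{-1/4}A'A)/(q^{1/2}-q^{-1/2})$. By (1), $\{z_u,z_{u'}\}$ is $0$ if $\det(u,u')=1$, and is $z_{u+u'}$ if $\det(u,u')=-1$.

Let $R'=R_{10,11}\,\phi_{11}\,R_{11,01}$. By (6), conjugation by $\phi_{11}R_{11,01}$ takes $\theta_{01}$ to
$$\phi_{11}z_{01}\phi_{11}^{-1}+z_{01}^{-1}=\{z_{10}+\phi_{11}z_{10}^{-1}\phi_{11}^{-1},\ \theta_{11}\}.$$
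By (6) again, conjugation by $R_{10,11}$ takes this to
$$\{\theta_{10},\ z_{11}+\phi_{10}^{-1}z_{11}^{-1}\phi_{10}\}=z_{01}+\phi_{10}^{-1}z_{01}^{-1}\phi_{10}.$$
Thus $R^{-1}R'$ commutes with $Y^\omega+Y^{-\omega}$, so it contains no power of $X^{-\alpha}$. Being interior, it equals $1$. Hence $R$ solves (3), and $R=S[\phi]$.

(ii) Put $\vartheta_{10}=\theta_{10}$, and $\vartheta_u=\Pi_u\theta_u\Pi_u^{-1}$ for $u\ne10$. Then $\vartheta_{10}$ and $\vartheta_{01}=M$ lie in $\mathcal A_i$.

For neighbors $u<u'$ let $\Pi=\Pi_u\phi_u$, or $\Pi=H_\alpha(X)$ if $u=10$. By (i), $\Pi_{u'}=\Pi R_{u,u'}$ and $\Pi_{u+u'}=\Pi R_{u,u+u'}$. So conjugation by $\Pi^{-1}$ takes $\vartheta_u,\vartheta_{u'},\vartheta_{u+u'}$ to
$$\theta_u,\qquad z_{u'}+\phi_u^{-1}z_{u'}^{-1}\phi_u,\qquad z_{u+u'}+\phi_u^{-1}z_{u+u'}^{-1}\phi_u .$$
It follows that $\vartheta_{u+u'}=\{\vartheta_{u'},\vartheta_u\}$. Every ray arises from $10$ and $01$ by repeatedly adding neighbors, so all $\vartheta_u$ lie in $\mathcal A_i$.

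Finally, let $f=e^\mu+e^{s_i\mu}$, with $\mu=\mu'+m\omega$ and $(\mu',\alpha)=0$. Then $f_u=Z_u^{\mu'}(z_u^m+z_u^{-m})$. The first factor lies in $\mathcal A_i$ and commutes with $\Pi_u$. The second is a polynomial in $\theta_u$. $\square$

## 2. Generalization to the Kac–Moody case.

**2.1.** Put
$$H=\prod_{\alpha\in R^+}H_\alpha,\qquad \phi=H/\bar H,\qquad S=S[\phi],\qquad \mathcal S=H(X)S .$$
Let $A$ be the algebra of series $\sum_{\mu\in P}c_\mu e^\mu$ over $\mathbb Q$ supported in finitely many sets $\mu_0-Q^+$. The subalgebra $A^W$ contains the characters of all integrable highest weight modules.

**Definition.** The *Macdonald operator* of $f\in A^W$ is
$$M_f=\mathcal S\,f(Y)\,\mathcal S^{-1}. \tag{7}$$

For each $i$, the algebra $\mathcal D$ is graded by $(\mathfrak h^*/\mathbb Z\alpha_i)^2$. We call an element *$s_i$-invariant* if all its homogeneous components lie in $\mathcal A_i$. So, after summation in the direction $\alpha_i$, it commutes with $s_i$ and creates no poles when applied to invariants. We call it *$W$-invariant* if this holds for every $i$.

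**2.2.** Let $\hat F$ be the completion of $F$ with respect to the total degree in the $t_\alpha$, the $t_\alpha^{-1}$ being small. Let $\mathcal D_0\subset\mathcal D$ be the subalgebra in which, for each $\mu$, the degrees of the $c_{\mu\nu}$ are bounded above. Since $\deg t^\rho(\gamma)=\operatorname{ht}\gamma$, it acts on series over $\hat F$ with support as in 2.1.

The coefficient of $e^{-\beta}$ in $\phi^{\pm1}$ has degree at most $\operatorname{ht}\beta$. So the coefficient of $X^{-\beta}Y^{-\gamma}$ in $S^{\pm1}$ has degree at most $\min(\operatorname{ht}\beta,\operatorname{ht}\gamma)$. In particular $\mathcal S^{\pm1}$ and $M_f$ lie in $\mathcal D_0$.

We write $f(q^\lambda t^\rho)\in\hat F$ for the result of the substitution $e^\nu\mapsto q^{(\lambda,\nu)}t^\rho(\nu)$.

**2.3. Theorem 2.** *Let $\mathfrak g$ be any symmetrizable Kac–Moody algebra.*

*(i) The map $f\mapsto M_f$ is an injective homomorphism, so the operators $M_f$ commute. Each of them is $W$-invariant.*

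*(ii) Let $f=e^\lambda+$ lower terms. Then $M_f=\sum a_\nu(X)T_\nu$, where $a_\nu=0$ unless $w\nu\le\lambda$ for all $w\in W$, and*
$$a_\lambda=t^\rho(\lambda)\prod_{\alpha\in R^+}\ \prod_{j=0}^{(\lambda,\alpha^\vee)-1}\frac{1-t_\alpha^{-1}q_\alpha^{-j}e^{-\alpha}}{1-q_\alpha^{-j}e^{-\alpha}} .$$
*The coefficients of $H(X)^{-1}M_fH(X)$ are rational functions of $X$.*

*(iii) For $\lambda\in P^+$, the series $P_\lambda=\mathcal Se^\lambda=e^\lambda+\cdots$ is $W$-invariant, and*
$$M_fP_\lambda=f(q^\lambda t^\rho)P_\lambda .$$
*Its coefficients lie in $\mathbb Q(q,t_\alpha)$ and are bar-invariant.*

*(iv) (duality and evaluation) For $\lambda,\mu\in P^+$,*
$$\frac{P_\lambda(q^\mu t^\rho)}{t^\rho(\lambda)H(q^\mu t^\rho)}=\frac{P_\mu(q^\lambda t^\rho)}{t^\rho(\mu)H(q^\lambda t^\rho)} .$$
*In particular,*
$$P_\lambda(t^\rho)=t^\rho(\lambda)\,\frac{H(t^\rho)}{H(q^\lambda t^\rho)}\,P_0(q^\lambda t^\rho).$$

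**2.4. Remarks.** 1. For $\mathfrak g=\widehat{sl}_n$, commuting affine Macdonald operators were constructed in [E, Theorem 5] as radial parts of central elements. That method is special to type $A$, and [E] does not compute the coefficients. We compare the two constructions in 4.3.

Other untwisted affine algebras give matrix-valued radial parts [Su]. The elliptic operators of Ruijsenaars and Cherednik belong to the critical level. We know of no earlier construction of operators as in Theorem 2 for an infinite root system outside type $A^{(1)}$.

2. In finite type $P_0=1$. For the orbit sum $f$ of a minuscule or quasi-minuscule weight, (i)–(iii) then show that $M_f$ is Macdonald's operator [M1]. So the $P_\lambda$ are his polynomials for the pair $(R,R^\vee)$, and (iv) reduces to identities proved by Cherednik.

3. Equation (9) below is a formal counterpart of the qKZB heat equation of Felder–Varchenko and Etingof–Varchenko. Compare also the operator $\mathcal T$ of [LNS].

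**2.5. Proof of Theorem 2.** (i) Only the invariance needs proof. Fix $i$, and write $H=H'H_{\alpha_i}$ and $\phi=\phi'\phi_{\alpha_i}$. Since $s_i$ permutes $R^+\setminus\{\alpha_i\}$, the series $H'$ and $\phi'$ are $s_i$-invariant. Moving all factors that belong to $\alpha_i$ to the right gives
$$\mathcal S=U\,\Pi_{01},\qquad U=H'(X)\prod_{10<u<01}\Pi_u\phi'_u\Pi_u^{-1}. \tag{8}$$

The homogeneous components of $H'$, $\phi'$ and $f$ for the grading by $\mathfrak h^*/\mathbb Z\alpha_i$ are $s_i$-invariant and bounded above, hence finite sums. By Theorem 1(ii), every factor of $U$ is $s_i$-invariant, and so is $\Pi_{01}f(Y)\Pi_{01}^{-1}$.

The factor of $U$ indexed by $(a,b)$ equals $1$ plus components of degree $(-a\beta,-b\beta)$, where $\beta\in Q^+$ is nonzero modulo $\alpha_i$. So each component of $U^{\pm1}$ is a finite sum of products of elements of $\mathcal A_i$. Therefore
$$M_f=U\bigl(\Pi_{01}f(Y)\Pi_{01}^{-1}\bigr)U^{-1}$$
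is $s_i$-invariant.

(iii) The eigenvalue equation follows from (7). Let $m=(\lambda,\alpha_i^\vee)$, and write $q,t$ for $q_{\alpha_i},t_{\alpha_i}$ in the next formula. By (5),
$$\Pi_{01}e^\lambda=\sum_{j=0}^m\frac{(t;q)_j(t;q)_{m-j}(q;q)_m}{(q;q)_j(q;q)_{m-j}(t;q)_m}\,e^{\lambda-j\alpha_i},$$
which is $s_i$-invariant. Since $U\in\mathcal D_0$, formula (8) expresses $P_\lambda$ as a coefficientwise convergent sum of $s_i$-invariant Laurent polynomials. So $P_\lambda$ is $W$-invariant.

Put $B=\tau'(S)=\prod_{0<b<a}\phi_{(a,b)}$. Equation (3) becomes
$$H(X)^{-1}\mathcal S=B\,\tau\bigl(\bar H(X)^{-1}\mathcal S\bigr). \tag{9}$$
The coefficient of each $X^{-\beta}$ in $B$ is a polynomial in the $Y^{-\alpha_j}$. Write $\mathcal S=\sum X^{-\beta}\mathcal S_\beta(Y)$. Then (9) expresses $(1-q^{(\beta,\beta)/2}Y^{-\beta})\mathcal S_\beta$ as a polynomial combination of the $\mathcal S_{\beta'}$ with $\beta'<\beta$. Hence the $\mathcal S_\beta$ are rational and are determined by (9). Their denominators do not vanish at $q^\lambda t^\rho$.

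Extend the bar to series $\sum X^{-\beta}c_\beta(Y)$ with rational $c_\beta$, by fixing $X$ and inverting $Y$. This automorphism conjugates $\tau$ to $\tau^{-1}$ and sends $\phi_{(a,b)}$ to $\phi_{(a,-b)}^{-1}$. The map $(a,b)\mapsto(a,a-b)$ reverses the order of the rays in $B$, so $\tau(\bar B)=B^{-1}$. Applying the bar and then $\tau$ to (9), we see that $\bar{\mathcal S}$ also solves (9). Thus $\bar{\mathcal S}=\mathcal S$, and $\bar P_\lambda=P_\lambda$.

(ii) By (i), the set $\{\nu:a_\nu\ne0\}$ is $W$-stable. It lies in $\lambda-Q^+$. Since $S$ is interior, $a_\lambda(X)T_\lambda=H(X)Y^\lambda H(X)^{-1}$, which gives the product.

We have just seen that the coefficients of the $X^{-\beta}$ in $S$ are rational in $Y$. As $S^*=S$, the coefficients of the $Y^{-\gamma}$ are rational in $X$. The same then holds for $Sf(Y)S^{-1}$.

(iv) The left side equals $q^{(\lambda,\mu)}S(q^\mu t^\rho,q^\lambda t^\rho)$, where $S(x,y)$ is the symbol of $S$. This double series converges by the degree bound in 2.2, and it is symmetric because $S^*=S$. $\square$

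## 3. The correction factor in the affine case.

**3.1.** In this section $\mathfrak g$ is of type $A_r^{(1)}$, $D_r^{(1)}$ or $E_r^{(1)}$, with $(\alpha_i,\alpha_i)=2$ and all $t_\alpha=t$. Let $\delta$ be the null root, $p=e^{-\delta}$, and $h=\operatorname{ht}\delta$. Let $m_1,\dots,m_r$ be the exponents of the finite root system. Being $W$-invariant and supported on $-Q^+$, the series $P_0$ is a power series in $p$.

**Theorem 3.** *Put $\varkappa(t)=\dfrac{1-t}{t^h-1}\displaystyle\sum_{j=1}^r(1-t^{m_j})$. Then*
$$P_0=\operatorname{Exp}\Bigl(\frac{p}{1-p}\cdot\frac{\varkappa(t)-q\,\varkappa(t^{-1})}{1-q}\Bigr).$$

**Remark.** Together with Theorem 2(iv), this gives a product formula for $P_\lambda(t^\rho)$. The series $P_0$ is an analogue, with two parameters, of the correction factor in [M2] and [BKP]. For the remaining infinite root systems we have no product formula for $P_0$.

**3.2.** We use two known results.

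(A) [KS, §6.1, Theorem 9]. Call a series in commuting variables $\xi_1,\dots,\xi_N$ *admissible* if it equals $\operatorname{Exp}(g/(1-q))$, where $g\in\mathbb Z[q^{\pm1}][[\xi]]$ has no constant term. If $\sum c_{\mathbf n}\xi^{\mathbf n}$ is admissible and $E$ is an integer-valued quadratic form, then $\sum q^{E(\mathbf n)}c_{\mathbf n}\xi^{\mathbf n}$ is admissible.

(B) Macdonald's constant term identity [C]. The part of $\prod_{\alpha\in R^+}\frac{1-e^{-\alpha}}{1-te^{-\alpha}}$ supported on $\mathbb Z\delta$ is
$$\operatorname{Exp}\Bigl(\frac p{1-p}(1-t)\sum_j(1-t^{m_j})\Bigr).$$

Put $\epsilon(\nu)=q^{(\nu,\nu)/2}t^\rho(\nu)$ and $\Gamma_\lambda e^\nu=\epsilon(\nu)\epsilon(\lambda)^{-1}e^\nu$. Then $\tau$ is conjugation by $\Gamma_\lambda$. So by (9), $P_\lambda$ solves
$$H^{-1}\mathsf P=B\,\Gamma_\lambda(\bar H^{-1}\mathsf P). \tag{10}$$

**3.3. Proof of Theorem 3.** Write $P_0=\operatorname{Exp}\bigl(\sum_m c_mp^m/(1-q)\bigr)$. Since $\delta$ is orthogonal to the roots, (10) gives
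$$P_0(p)/P_0(t^{-h}p)=H\cdot B\Gamma_0(\bar H^{-1}).$$
The right side has coefficients in $\mathbb Q(q)[t^{\pm1}]$. Hence $c_m\in\mathbb Q(q)\otimes\mathbb Q(t)$.

Let $\phi=\sum\phi_\beta e^{-\beta}$. Expanding (2), we find that the symbol of $S$ is
$$\sum_{(\beta_u)}q^{E}\prod_{u=(a,b)}\phi_{\beta_u}x^{-a\beta_u}y^{-b\beta_u}, \tag{11}$$
where the sum is over finitely supported families $\beta_u\in Q^+$. Writing $u=(a,b)$, $u'=(a',b')$ and $\|\beta\|^2=(\beta,\beta)$, the exponent is
$$E=\sum_u\frac{ab}2\|\beta_u\|^2+\sum_{u<u'}ba'(\beta_u,\beta_{u'})=\frac12\int_0^\infty\Bigl\|\sum_{b/a>\sigma}a\beta_u\Bigr\|^2d\sigma .$$

We have $\phi=\operatorname{Exp}\bigl(\frac{t+q/t-1-q}{1-q}\sum_{\alpha\in R^+}e^{-\alpha}\bigr)$. Modulo a given total height, only finitely many pairs $(u,\alpha)$ contribute to (11). For each pair, introduce three independent variables standing for $x^{-a\alpha}y^{-b\alpha}$ multiplied by $t$, $t^{-1}$ and $1$. Without the factor $q^E$, the sum (11) is admissible in these variables, and $E$ is an integer-valued quadratic form in their exponents.

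By (A), the symbol of $\mathcal S$ therefore equals $\operatorname{Exp}(g/(1-q))$, where $g$ has coefficients in $\mathbb Z[q^{\pm1},t^{\pm1}]$. The degree bound of 2.2 allows the substitution $y=t^\rho$. So $c_m\in\mathbb Z[q^{\pm1}]((t^{-1}))$.

The form is positive semidefinite on the root lattice. Thus $E\ge0$, with equality exactly when every $\beta_u$ is a multiple of $\delta$. At $q=0$ we have $H=1$, and $\phi$ becomes the product in (B). So the $c_m$ are regular at $q=0$. Moreover, $P_0|_{q=0}$ is the product, over all rays $(a,b)$ with $a,b\ge1$, of the series (B) evaluated at $p^at^{-hb}$. This gives $c_m(0,t)=\varkappa(t)$ for every $m\ge1$.

Now $c_m$ lies in both $\mathbb Q(q)\otimes\mathbb Q(t)$ and $\mathbb Z[q]((t^{-1}))$, so it is a polynomial in $q$ over $\mathbb Q(t)$. Bar-invariance of $P_0$ says that $c_m(q,t)=-q\,c_m(q^{-1},t^{-1})$. Hence $c_m=\varkappa(t)-q\varkappa(t^{-1})$. $\square$

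**3.4.** The next lemma allows us to put $t=q^k$. Let $\mathcal R\subset\mathbb Q[[q,t]]$ be the ring obtained from $\mathbb Q[q,t]$ by inverting all $1-q^it^j$ with $i,j\ge0$ and $i+j>0$.

**Lemma 1.** *For $\lambda\in P^+$, the coefficients of $P_\lambda$ lie in $\mathcal R$. For each integer $k\ge1$, the series $P_\lambda|_{t=q^k}$ is the only $W$-invariant solution $e^\lambda+\cdots$ of (10) at $t=q^k$.*

*Proof.* Let $\mathsf P=\sum_{\mu\le\lambda}c_\mu e^\mu$ be a $W$-invariant solution. If $\mu$ is not dominant, then $c_\mu=c_{s_i\mu}$ with $s_i\mu>\mu$ for some $i$.

Let $\mu<\lambda$ be dominant. Take the coefficient of $e^\mu$ in (10) and multiply it by $\epsilon(\lambda)/\epsilon(\mu)$. The operator $Z_{(a,b)}^{-\beta}$ sends $e^\nu$ to $(\epsilon(\nu-a\beta)/\epsilon(\nu))^{b/a}e^{\nu-a\beta}$. So the right side becomes a sum over chains $\mu=\nu_0<\dots<\nu_m$, with $\nu_j-\nu_{j-1}=a_j\beta_j$ and increasing slopes $\sigma_j=b_j/a_j\in(0,1)$. With $\sigma_0=0$ and $\sigma_{m+1}=1$, a chain contributes
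$$\prod_{j=1}^m\phi_{\beta_j}\cdot\prod_{j=0}^m\bigl(\epsilon(\nu_j)/\epsilon(\mu)\bigr)^{\sigma_{j+1}-\sigma_j}\cdot(\bar H^{-1}\mathsf P)_{\nu_m}.$$

Since $\mu$ is dominant, $(\nu,\nu)\ge(\mu,\mu)$ for all $\nu\ge\mu$. So the second product has a nonnegative exponent of $q$. Its exponent of $t$ is $\sum(a_j-b_j)\operatorname{ht}\beta_j\ge\sum\operatorname{ht}\beta_j$. The coefficients of $e^{-\beta}$ in $\phi$ and $H^{-1}$ lie in $t^{-\operatorname{ht}\beta}\mathcal R$, and those of $\bar H^{-1}$ lie in $\mathcal R$. Therefore
$$\bigl(1-\epsilon(\lambda)/\epsilon(\mu)\bigr)c_\mu\in\sum_{\nu>\mu}\mathcal R\,c_\nu .$$
The factor on the left is a unit of $\mathcal R$, and remains nonzero at $t=q^k$. Both claims follow by induction on $\operatorname{ht}(\lambda-\mu)$. $\square$

## 4. Traces of intertwiners and the affine Macdonald conjectures.

**4.1.** Let $\mathfrak g=\widehat{sl}_n$ with $n\ge2$, and let $(\rho,\alpha_i)=1$. Fix an integer $k\ge1$, and put
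$$l=k-1,\qquad q=v^{-2},\qquad t=q^k,\qquad t^\rho(\nu)=t^{(\rho,\nu)}.$$
We use the quantum affine algebra $U_v$ in the conventions of [L]:
$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .$$

Let $V$ be the evaluation module $S^{nl}\mathbb C^n$. It has a basis $b_{\mathbf a}$, where $\mathbf a\in\mathbb Z_{\ge0}^n$ and $\sum a_i=nl$. With indices modulo $n$,
$$E_ib_{\mathbf a}=[a_{i+1}]b_{\mathbf a+\varepsilon_i-\varepsilon_{i+1}},\qquad F_ib_{\mathbf a}=[a_i]b_{\mathbf a-\varepsilon_i+\varepsilon_{i+1}} .$$
The zero weight space is spanned by $b_0=b_{(l,\dots,l)}$. The diagonal form $(b_{\mathbf a},b_{\mathbf a})_V=\prod_i([a_i]!/[l]!)$ makes $E_i$ and $F_i$ adjoint.

Let $L$ be a module with highest weight $\lambda+l\rho$. Let $\Phi:L\to L\,\hat\otimes\,V$ be an intertwiner whose highest matrix coefficient is $b_0$. For $a\in U_v$ put
$$\Psi[a]=e^{-l\rho}\sum_\mu e^\mu\operatorname{Tr}|_{L[\mu]}(\Phi a).$$
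We regard values in $V[0]$ as scalars. The intertwiner exists and is unique in the following two cases [E], [EK2].

* $L$ is a generic Verma module. Then $\Psi[1]=\hat\Psi e^\lambda$ for a series $\hat\Psi=\sum X^{-\beta}\Psi_\beta(Y)$ with rational $\Psi_\beta$.
* $\lambda\in P^+$ and $L$ is irreducible. Then we put $\chi_\lambda=e^{l\rho}\Psi[1]$. The ratio $J_\lambda=\chi_\lambda/\chi_0$ is the affine Macdonald polynomial of [EK2].

Define
$$N_s=\frac{(sp;p)_\infty^n}{(s^np;p)_\infty}\prod_{\alpha\in R^+}(1-se^{-\alpha}).$$
Then $D=N_1$ is the Weyl–Kac denominator. Also put
$$c=n\,\frac{(1-t)(q/t-1)}{1-q}-\frac{(1-t^n)(q^n/t^n-1)}{1-q^n},\qquad \zeta(p,p')=\operatorname{Exp}\Bigl(\frac{c\,pp'}{(1-p)(1-p')}\Bigr).$$

**4.2. Theorem 4.** $D(X)\hat\Psi=S\cdot\zeta(X^{-\delta},Y^{-\delta})$.

**Theorem 5.** *For all $n\ge2$ and $k\ge1$ the following hold.*

*(i) (denominator identity)*
$$\chi_0=e^{l\rho}\prod_{j=1}^{l}N_{v^{2j}} .$$

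*(ii) (evaluation identity) For $\lambda\in P^+$,*
$$J_\lambda(v^{2k\rho})=v^{2k(\lambda,\rho)}\prod_{j=0}^{l}\frac{N_{v^{-2j}}(v^{2(\lambda+k\rho)})}{N_{v^{-2j}}(v^{2k\rho})}.$$
*Here $f(v^\mu)$ denotes the substitution $e^\nu\mapsto v^{(\mu,\nu)}$, and both sides converge $v^{-1}$-adically.*

**4.3. Remarks.** 1. The operators $\tilde M^{\hat\omega_r}$ of [E, Theorem 5] are determined by having the Verma traces as eigenfunctions. The parameters $q^2,t^2$ of [E] are our $q,t$. Apart from the shift by $e^{l\rho}$, these operators are therefore $\hat\Psi f(Y)\hat\Psi^{-1}$, where $f$ is a fundamental character. By Theorem 4 they equal
$$\Xi\, M_f\,\Xi^{-1},\qquad \Xi=D(X)^{-1}H(X)^{-1}\zeta(X^{-\delta},Y^{-\delta}).$$
The coefficients of $\hat\Psi$ are Laurent polynomials in $t^{1/2}$, so this holds for generic $t$ as well.

2. Theorem 5 consists of the two conjectures of Rains, Sun and Varchenko [RSV], whose $q$ is our $v$. They refine and correct statements in [EK2, §11], and were proved in [RSV] for $n=k=2$. We prove (ii) as an identity of formal series and do not study its convergence for numerical $v$.

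3. In type $A$ there is a parallel theory of affine Laumon series. See [Sh] and [LNS], and the recent papers [DK] on a difference equation and [Ko] on the stationary case. We do not use these series or identify them with $S$.

**4.4.** The proof of Theorem 4 rests on the following characterization of the products (2).

**Lemma 2.** *Let $G=\sum X^{-\beta}G_\beta(Y)$, where the $G_\beta$ are rational and regular at the two points $\{Y^{-\alpha_i}=0\}$ and $\{Y^{\alpha_i}=0\}$. Assume that:*

*(a) the expansion of $G$ at the first point is interior and fixed by $*$;*

*(b) the coefficients of the $X^{-\beta}$ in $C=G\tau(G)^{-1}$ are Laurent polynomials in $Y$.*

*Then $G=S[\psi]$, where $\psi(X)^{-1}$ is the value of $G$ at the second point.*

*Proof.* Consider the monomials $X^{-\beta}Y^{-\gamma}$ of $C$. Expansion at the first point shows that $\gamma\ge0$. At the second point, $G$ has $\gamma\le0$, while $\tau(G)$ has $\gamma\le\beta$, and its part with $\gamma=\beta$ is $\psi_{11}^{-1}$. So $C$ has $\gamma\le\beta$, and its part with $\gamma=\beta$ is $\psi_{11}$.

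Write $C=C'\psi_{11}$, so that $G=C'\,\psi_{11}\,\tau(G)$. On the nonconstant monomials of these three factors, $\operatorname{ht}\gamma-\operatorname{ht}\beta$ is respectively negative, zero and positive. Such a factorization is unique, by induction on total height. Applying $*$ therefore gives $C'=\tau(G)^*=\tau'(G)$. Thus $G$ is an interior solution of (3). $\square$

We apply the lemma to $G=D(X)\hat\Psi$. Paragraph 4.5 verifies regularity and (a), paragraph 4.6 verifies (b), and 4.7 computes $\psi$.

**4.5.** The symmetry in (a) is a case of the symmetry identity of [EV] and [Su]. We derive it in the form we need.

Identify the Verma module with $\mathbf f=U_v^-=\bigoplus_{\gamma\in Q^+}\mathbf f_\gamma$. Give $\mathbf f$ Lusztig's form, rescaled so that $(F_i,F_i)=-(v-v^{-1})^{-1}$. Put $y=q^{\lambda+k\rho}$. Pairing with the first tensor factor turns $\Phi(1)$ into a linear map $\xi_y:\mathbf f\to V$. By [L, 3.1.6], the conditions on $\Phi(1)$ read
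$$\xi_y(1)=b_0,\qquad \xi_y\bigl(F_ig-v^{(\gamma+\alpha_i,\alpha_i)}y^{\alpha_i}gF_i\bigr)=E_i\,\xi_y(g)\qquad(g\in\mathbf f_\gamma). \tag{12}$$

Solve (12) recursively using bases of $\mathbf f_\gamma$ made of elements $F_ig$. This shows that (12) determines $\xi_y$, and that $\xi_y$ is regular at $\{y^{\alpha_i}=0\}$. At that point $\Phi(1)=\Theta(1\otimes b_0)$, where $\Theta$ is the quasi-$R$-matrix [L, 4.1.2]. Using bases made of elements $gF_i$ instead, we see that $y^\gamma\xi_y|_{\mathbf f_\gamma}$ is regular at $\{y^{-\alpha_i}=0\}$.

For $m\in\mathbf f\,\hat\otimes\,V$, take the trace of the map $f\mapsto\Delta(f)m$ on $\mathbf f$, weighting $\mathbf f_\beta$ by $e^{-\beta}$. Let $\operatorname{tr}(m)$ be $D$ times the $b_0$-component of this trace. Then:

* $\operatorname{tr}(1\otimes b_0)=1$;
* $\operatorname{tr}(\mathbf f_\gamma\otimes V)$ is divisible by $e^{-\gamma}$;
* the symbol of $G$ is $\operatorname{tr}\Phi(1)$, with $x^\mu=e^\mu$.

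Moving right multiplication by $f$ around the trace gives
$$\operatorname{tr}(\Delta(f)m)=e^{\beta}\operatorname{tr}\bigl(m\cdot(f\otimes1)\bigr),\qquad f\in\mathbf f_\beta. \tag{13}$$

Take $f=F_i$ and $m=g\otimes b$, with $g\in\mathbf f_\gamma$ and $b$ of weight $\gamma+\alpha_i$. Then (13) becomes
$$\operatorname{tr}\bigl((F_ig-v^{(\gamma+\alpha_i,\alpha_i)}x^{\alpha_i}gF_i)\otimes b\bigr)=-v^{(\gamma+\alpha_i,\alpha_i)}\operatorname{tr}(g\otimes F_ib).$$
Comparison with (12) gives $\operatorname{tr}(g\otimes b)=n_\gamma(\xi_x(g),b)_V$ for $g\in\mathbf f_\gamma$, where $n_\gamma=(-v)^{\operatorname{ht}\gamma}v^{(\gamma,\gamma)/2}$. Hence
$$G(x,y)=\sum_\gamma n_\gamma\sum_s\bigl(\xi_x(g_s),\xi_y(g_s^*)\bigr)_V, \tag{14}$$
where $g_s$ and $g_s^*$ are dual bases of $\mathbf f_\gamma$.

This expression is symmetric in $x$ and $y$, and its term of index $\gamma$ is divisible by $x^{-\gamma}y^{-\gamma}$. This proves regularity and (a). It also shows that
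$$\psi^{-1}=\operatorname{tr}\bigl(\Theta(1\otimes b_0)\bigr).$$

**4.6.** We use the radial part argument of [EK1] and [E]. For any $L$, the intertwining property and cyclicity of the trace give
$$\Psi[aE_i]=e^{-\alpha_i}\bigl(\Psi[E_ia]-E_i\Psi[aK_i]\bigr),\qquad \Psi[F_ia]=F_i\Psi[a]+e^{-\alpha_i}K_i^{-1}\Psi[aF_i].$$
Apply these repeatedly to elements written in the order $U^-U^0U^+$. Each step either shortens the word or gains a factor $e^{-\alpha_i}$. So for $a$ of weight zero we get $\Psi[a]=\mathcal O_a\Psi[1]$. Here $\mathcal O_a$ is independent of $L$, and its coefficient of each $X^{-\beta}$ is a Laurent polynomial in $Y^{1/2}$.

Let $\Omega=\sum_\beta\Omega_\beta$ be the Casimir element [L, 6.1], where $\Omega_\beta\in U^-_{-\beta}U^0U^+_\beta$. The series $\Psi[\Omega_\beta]$ is divisible by $e^{-\beta}$ for generic Verma modules. Hence $\mathcal O_{\Omega_\beta}$ is divisible by $X^{-\beta}$, and $\mathcal O=\sum\mathcal O_{\Omega_\beta}$ converges.

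The element $\Omega$ acts on $L[\lambda+l\rho-\beta]$ by $q^{(\beta,\beta)/2}y^{-\beta}$. Therefore
$$\Gamma_\lambda\Psi[1]=\mathcal O\,\Psi[1]\quad\text{for every }L,\qquad \mathcal O=\tau(\hat\Psi)\hat\Psi^{-1}. \tag{15}$$
The second formula shows that only integral powers of $Y$ occur in $\mathcal O$. This proves (b).

**4.7.** We use the factorization of $\Theta$ along Beck's convex order [Be], [Da]; see also [FR]. There is a total order on $R^+\cup\{\delta\}$ such that $\Theta=\prod_\beta\Theta_\beta$, in increasing order, with the following properties.

* For real $\beta$,
$$\Theta_\beta=\sum_j(-1)^jv^{-j(j-1)/2}\frac{(v-v^{-1})^j}{[j]!}F_\beta^j\otimes E_\beta^j,$$
where $(E_\beta,F_\beta)$ is the image of some $(E_i,F_i)$ under the braid group.

* Let $\tilde C(v)$ be the inverse of the matrix $([a_{ij}])_{1\le i,j<n}$. Let $h_{i,\pm m}\in U_v^\pm$ be Drinfeld's imaginary generators, multiplied by central factors. Then
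$$\Theta_\delta=\exp\Bigl(-(v-v^{-1})\sum_{m\ge1}\frac m{[m]}\sum_{i,j}\tilde C_{ij}(v^m)\,h_{i,-m}\otimes h_{j,m}\Bigr).$$

* For each $\beta$ there is a linear form $\ell$ that vanishes on $\beta$, is negative on earlier roots, and is positive on later ones. Let $f=F_\beta$, or $f=h_{i,-m}$ if $\beta=\delta$, and let $|f|\in Q^+$ be its degree. Then $\Delta(f)-f\otimes K_{|f|}^{-1}-1\otimes f$ is a sum of terms $f'\otimes f''$ with $\ell(|f'|)<0$.

We have $\Delta(f)\Theta=\Theta\bar\Delta(f)$, where $\bar\Delta$ is the opposite coproduct conjugated by a Cartan factor. Thus
$$\Theta_{<\beta}^{-1}\Delta(f)\Theta_{<\beta}=\Theta_{\ge\beta}\bar\Delta(f)\Theta_{\ge\beta}^{-1}.$$
In the first tensor factor, the left side has $\ell\le0$ and the right side has $\ell\ge0$. So both sides equal $f\otimes K_{|f|}^{-1}+1\otimes f$. This is the twisting property of Khoroshkin and Tolstoy.

Put $\operatorname{tr}_\beta(m)=\operatorname{tr}(\Theta_{<\beta}m)$. Then (13) gives
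$$\operatorname{tr}_\beta(fg\otimes K_{|f|}^{-1}b)+\operatorname{tr}_\beta(g\otimes fb)=e^{|f|}\operatorname{tr}_\beta(gf\otimes b). \tag{16}$$
Modulo any fixed height the product for $\Theta$ is finite. So $\psi^{-1}$ is the product over $\beta$ of the ratios
$$r_\beta=\operatorname{tr}_\beta(\Theta_\beta(1\otimes b_0))\,/\operatorname{tr}_\beta(1\otimes b_0).$$

*Real roots.* Put $z=e^{-\beta}$. For $b$ of weight $j\beta$, equation (16) gives
$$\operatorname{tr}_\beta(F_\beta^j\otimes b)=\frac{z^j}{(qz;q)_j}\operatorname{tr}_\beta(1\otimes F_\beta^jb).$$
The braid group acts on $V$ and preserves $V[0]$. Hence $F_\beta^jE_\beta^jb_0=\prod_{s=1}^j[l+s][k-s]\,b_0$, as for a simple root. The $q$-Gauss sum [GR, (II.8)] now yields
$$r_\beta=\sum_j\frac{(t;q)_j(q/t;q)_j}{(q;q)_j(qz;q)_j}z^j=\phi_\beta^{-1}.$$

*The imaginary root.* The $h_{i,-m}$ commute with each other and act on $b_0$ by scalars, and $K_\delta=1$ on $V$. So by (16), $r_\delta$ is obtained from $\Theta_\delta$ by replacing each generator with its eigenvalue on $b_0$ and multiplying the $m$-th term of the exponent by $p^m/(1-p^m)$.

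The vector $b_0$ corresponds to the tableau $1^l2^l\cdots n^l$. The tableau formula for the $q$-character of $V$ [FM] gives the eigenvalues
$$h_{i,m}=\frac{[m]}m\,\mathsf a^mw^{im}\,\frac{(1-v^{2lm})(1-v^{2km})}{1-v^{2m}}\qquad(m\ne0),$$
where $w=v^{\pm(2k-1)}$ and $\mathsf a$ is a constant. The sign and the constant depend on conventions, and both drop out below.

Put $\Lambda_j=v^j+v^{-j}-w^j-w^{-j}$. Then $h_{i,-1}h_{j,1}=-w^{j-i}\Lambda_1^2/(v-v^{-1})^2$ on $b_0$. Up to boundary terms at $i=1$ and $i=n-1$, the vectors $(w^{\pm i})$ are eigenvectors of $([a_{ij}])$ with eigenvalue $\Lambda_1$. Using $\tilde C_{11}=\tilde C_{n-1,n-1}=[n-1]/[n]$ and $\tilde C_{1,n-1}=1/[n]$, we obtain
$$\Lambda_1^2\sum_{i,j}\tilde C_{ij}(v)\,w^{j-i}=n\Lambda_1-\Lambda_n/[n].$$
So the term $m=1$ of the exponent of $\Theta_\delta$ takes the value
$$\frac{n\Lambda_1}{v-v^{-1}}-\frac{\Lambda_n}{v^n-v^{-n}}=-c .$$
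The $m$-th term is obtained from this by $v\mapsto v^m$ and division by $m$. Therefore $r_\delta=\operatorname{Exp}(-cp/(1-p))$.

We conclude that $\psi=\phi\cdot\operatorname{Exp}(cp/(1-p))$. The elements $X^{-\delta}$ and $Y^{-\delta}$ commute with all $\phi_u$. So $S[\psi]=S\,\zeta(X^{-\delta},Y^{-\delta})$, and Lemma 2 proves Theorem 4. $\square$

**4.8. Proof of Theorem 5.** Let $\lambda\in P^+$, and put $p_\lambda=q^{(\lambda,\delta)}t^n$. By (15) and Theorem 4, the series
$$\mathsf P=HD\,e^{-l\rho}\chi_\lambda\,/\,\zeta(p,p_\lambda^{-1})$$
solves (10) at $t=q^k$.

By [EK2, §11], $\chi_\lambda$ equals $e^{l\rho}\prod_{j=1}^l\prod_{\alpha\in R^+}(1-v^{2j}e^{-\alpha})$ times a $W$-invariant series. This also follows from the rank one case [EK1], by restricting $L$ to each $U_v(sl_2)$. Since $H^{-1}=\prod_{j=0}^l\prod_{\alpha\in R^+}(1-v^{2j}e^{-\alpha})$, the series $\mathsf P$ is $W$-invariant. Lemma 1 now gives
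$$\chi_\lambda=e^{l\rho}D^{-1}H^{-1}\,\zeta(p,p_\lambda^{-1})\,P_\lambda|_{t=q^k}. \tag{17}$$

Put $d=\sum_{j=0}^l(nq^j-q^{nj})$, so that $c=\bar d-d$. In type $A_{n-1}^{(1)}$ we have $\varkappa(t)=1+n(1-t)/(t^n-1)$. At $t=q^k$, Theorem 3 and the definition of $\zeta$ therefore give
$$P_0=\operatorname{Exp}\Bigl(\frac p{1-p}\Bigl(\frac c{1-p_0}-\bar d\Bigr)\Bigr),\qquad \zeta(p,p_\lambda^{-1})=\operatorname{Exp}\Bigl(\frac{-c\,p}{(1-p)(1-p_\lambda)}\Bigr). \tag{18}$$

(i) By (17) and (18),
$$e^{-l\rho}D\chi_0=H^{-1}\operatorname{Exp}\Bigl(-\frac{\bar d\,p}{1-p}\Bigr)=\prod_{j=0}^lN_{v^{2j}}.$$
The factor with $j=0$ is $D$.

(ii) For generic $t$, apply the bar to the evaluation formula of Theorem 2(iv). Since $\bar P_\lambda=P_\lambda$, we get
$$P_\lambda(t^{-\rho})=t^{-(\lambda,\rho)}\,\frac{\bar H(t^{-\rho})}{\bar H(q^{-\lambda}t^{-\rho})}\,P_0(p_\lambda).$$
By Lemma 1, both sides converge in $t^{-(\lambda,\rho)}\mathbb Q[[q,t]]$, so we may put $t=q^k$. Then $t^{-\rho}=v^{2k\rho}$, and at this point $p=p_0=q^{nk}$.

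The Laurent polynomials $c$ and $\bar d$ have order at least $-nl$ in $q$. So the series (18) converge $q$-adically at $p=p_0$ and $p=p_\lambda$, and
$$\frac{P_0(p_\lambda)\,\zeta(p_0,p_\lambda^{-1})}{P_0(p_0)\,\zeta(p_0,p_0^{-1})}=\operatorname{Exp}\Bigl(-d\Bigl(\frac{p_\lambda}{1-p_\lambda}-\frac{p_0}{1-p_0}\Bigr)\Bigr).$$
Combining these formulas with (17) and the identity
$$\bar H^{-1}\operatorname{Exp}\Bigl(-\frac{d\,p}{1-p}\Bigr)=\prod_{j=0}^lN_{v^{-2j}}$$
gives (ii). $\square$
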